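\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}

\title{Kodaira vanishing fails for smooth Fano fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smooth Fano varieties of dimension at most three satisfy Kodaira vanishing in every characteristic, and counterexamples are known from dimension five on. We settle the remaining dimension by constructing smooth Fano fourfolds $X$ in characteristic $2$ with $H^3(X,\OO_X)\neq 0$ and $\chi(\OO_X)=0$; these fourfolds do not lift to characteristic $0$ and contain no free rational curve.
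\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field and let $p\geq 0$ be its characteristic. By a Fano variety we mean a \emph{smooth} connected projective $k$-scheme $X$ such that $\omega_X^{-1}$ is ample. We say that $X$ satisfies Kodaira vanishing if $H^i(X,M^{-1})=0$ for all ample line bundles $M$ and all $i<\dim X$. This always holds if $p=0$, and it implies $H^i(X,\OO_X)=0$ for $i>0$, hence $\chi(\OO_X)=1$.

If $p>0$, the situation depends on the dimension. Fano curves and surfaces lift to the ring of Witt vectors $W(k)$ and satisfy Kodaira vanishing. The same is true for Fano threefolds by work of Kawakami and Tanaka \cite{KT}; the vanishing of the higher cohomology of $\OO_X$ in this dimension goes back to Shepherd-Barron \cite{SB} and Kawakami \cite{Kawakami}. On the other hand, Kodaira vanishing fails on a Fano sixfold in characteristic $2$ by Haboush, Lauritzen, and Rao \cite{HL,LR}. Totaro \cite{Totaro} found counterexamples for every $p>0$, among them a fivefold for $p=2$. To the best of our knowledge, the case of fourfolds has remained open.

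Our goal is to settle this case. Suppose that $p=2$. We consider quartic hypersurfaces $P\subseteq \PP^{n+1}$ that are invariant under the derivation
$$
\delta=\eps x_0^2\frac{\partial}{\partial x_0}+x_1^2\frac{\partial}{\partial x_1}+\dots+x_{n+1}^2\frac{\partial}{\partial x_{n+1}},\qquad \eps\in\{0,1\}.
$$
We will see that the quotient $X$ of a general such $P$ by $\delta$ is smooth, and this leads to our main result.

\begin{Theorem}\label{Main}
Let $p=2$ and $n\geq 4$. Then, there is a Fano variety $X$ of dimension $n$ with an ample line bundle $L$ such that $\omega_X\cong L^{3-n}$ and the following hold:
\begin{enumerate}
\item $H^i(X,L^{-i})\neq 0$ for all $0<i<n$.
\item $H^3(X,\OO_X)\neq 0$ and $\chi(\OO_X)=0$.
\item There is a homomorphism $L^2\to\Omega_X$ with only finitely many zeros.
\end{enumerate}
\end{Theorem}

A more precise version is given in Theorem \ref{Mainwithdetails}. Note that $L=\omega_X^{-1}$ if $n=4$, so in this case Kodaira vanishing already fails for the anticanonical bundle. The second and third property have the following consequences.

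\begin{Corollary}\label{cor: pathologies}
The varieties of Theorem \ref{Main} lift neither to characteristic $0$ nor to $W_2(k)$. They contain no free rational curve, so they are neither separably uniruled nor stably rational.
\end{Corollary}

Combined with the results in low dimension recalled above, this determines the exact range in which Fano varieties have the properties in question.

\begin{Corollary}\label{cor: threshold}
For an integer $n\geq 1$, the following are equivalent, where $k$ ranges over all algebraically closed fields of positive characteristic:
\begin{enumerate}
\item $n\leq 3$.
\item Every Fano variety of dimension $n$ satisfies Kodaira vanishing.
\item Every Fano variety $X$ of dimension $n$ satisfies $\chi(\OO_X)=1$.
\item Every Fano variety of dimension $n$ lifts to characteristic $0$.
\end{enumerate}
\end{Corollary}

Further invariants of $X$ depend on $\eps$, and we calculate them in Section \ref{sec: computing}. Below, $\Pic_X^\tau$ is the group scheme of numerically trivial line bundles. For $\eps=0$, all three intermediate cohomology groups of $\OO_X$ are non-zero and the Picard scheme is non-reduced, while for $\eps=1$ the anticanonical system is empty.

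\begin{Corollary}\label{cor: table}
Let $X$ be one of the fourfolds of Theorem \ref{Mainwithdetails}. Then, $X$ has Picard number $1$, its Chern numbers satisfy $c_1^4=2$ and $c_4=90$, and the cohomology of $\OO_X$, the number $h^0(\omega_X^{-1})$, and $\Pic_X^\tau$ are as in Table \ref{table}.
\end{Corollary}

\begin{table}[!htb]
\centering
$$
\begin{array}{|c||c|c|c||c||c|}\hline
\eps & h^1(\OO_X) & h^2(\OO_X) & h^3(\OO_X) & h^0(\omega_X^{-1}) & \Pic_X^\tau\\ \hline\hline
1 & 0 & 0 & 1 & 0 & (\ZZ/2\ZZ)^6\\ \hline
0 & 1 & 1 & 1 & 1 & (\ZZ/2\ZZ)^5\times\alpha_2\\ \hline
\end{array}
$$
\caption{Invariants of the Fano fourfolds}
\label{table}
\end{table}

\begin{Remark}
The ingredients of the construction have the following origins:
\begin{itemize}
\item Smooth varieties were obtained as free quotients of singular ones by infinitesimal group schemes by Bombieri and Mumford \cite{BM}. Avoiding the fixed points by passing to a general invariant hypersurface is the method of Godeaux and Serre \cite{Serre}.
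\item The relation between inseparable covers such as $P\to X$ and the failure of Kodaira vanishing was developed by Ekedahl \cite{Ekedahl}, see also \cite[Section II.6]{Kollar}. For $n=2$, our recipe gives surfaces of general type with $H^1(X,\omega_X^{-1})\neq 0$. Surfaces with this property were found by Ekedahl, and our varieties are higher-dimensional analogues of them. Maddock \cite{Maddock} used quotients of this kind to construct irregular del Pezzo surfaces over imperfect fields.
\item The analogue of $\delta$ in characteristic $3$ appears in Hirokado's construction of a non-liftable Calabi--Yau threefold \cite{Hirokado}.
\end{itemize}
The observation that makes dimension four possible is Proposition \ref{prop: bertini}: invariants of degree $4$ already suffice for Bertini's theorem.
\end{Remark}

\begin{Remark}
All our examples are in characteristic $2$. We do not decide whether Kodaira vanishing can fail on a Fano fourfold in odd characteristic.
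\end{Remark}

\section{Notation and generalities on derivations}\label{sec: notation}

From now on, we assume $p=2$ and we fix $n\geq 4$ and $\eps\in\{0,1\}$. The following notation is used in the rest of the article.

\begin{itemize}
\item $S=k[x_0,\dots,x_{n+1}]$ carries its standard grading, $\PP=\Proj S$, and $\partial_m=\partial/\partial x_m$.
\item $\delta$ is the derivation of $S$ from the introduction. It raises degrees by $1$. Both $\delta^2$ and $[\partial_m,\delta]$ are derivations that kill all variables, so
\begin{equation}\label{eq: relations}
\delta^2=0\qquad\text{and}\qquad \partial_m\delta=\delta\partial_m .
\end{equation}
\item $A=\ker\delta$ is a graded subalgebra of $S$. It contains all squares, so it is finitely generated and $S$ is finite over $A$. We set $W=\Proj A$. The morphism $q\colon\PP\to W$ is a finite universal homeomorphism.
\item $\Sigma\subseteq\PP$ is the set of common zeros of the cubics
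$$
\delta(x_ix_j)=\delta(x_j)x_i+\delta(x_i)x_j\in A_3 .
$$
If $\eps=1$, these cubics are $x_ix_j(x_i+x_j)$, so $\Sigma=\PP^{n+1}(\FF_2)$. If $\eps=0$, the cubics involving $x_0$ are $x_0x_j^2$ with $j\geq1$, so $\Sigma$ consists of $[1:0:\dots:0]$ and the $\FF_2$-points of the hyperplane $x_0=0$. In both cases, $\Sigma$ is finite.
\item $U=\PP\setminus\Sigma$ and $V=W\setminus q(\Sigma)$. We also write $q$ for the restrictions of $q$.
\end{itemize}

The local structure of $q$ will follow from this standard lemma.

\begin{Lemma}\label{lem: slice}
Let $B$ be a smooth integral $k$-algebra, let $D$ be a $k$-derivation of $B$ with $D^2=0$, and let $u\in B$ satisfy $D(u)=1$. Set $C=\ker D$ and $a=u^2\in C$. Then:
\begin{enumerate}
\item $B=C\oplus Cu\cong C[T]/(T^2-a)$, and the image of $D$ is $C$.
\item $C$ is smooth, the form $da\in\Omega_C$ has no zeros, and
$$
\Omega_B=\bigl(B\otimes_C(\Omega_C/C\,da)\bigr)\oplus B\,du .
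$$
\end{enumerate}
\end{Lemma}

\begin{proof}
For $b\in B$, we have $b=D(ub)+D(b)u$, and both coefficients lie in $C$ because $D^2=0$. For $c,c'\in C$, we have $D(c+c'u)=c'$. This proves Claim (1).

Since $B$ is finite and faithfully flat over $C$, the algebra $C$ is of finite type and regular, hence smooth. The formula for $\Omega_B$ follows from Claim (1), as $d(T^2-a)=da$. Finally, $\Omega_B$ and $\Omega_C$ are locally free of the same rank, so the formula shows that $da$ does not vanish at any closed point.
\end{proof}

\section{The quotient of projective space}\label{sec: quotient}

In this section, we describe $V$ and its cotangent bundle, and we find smooth projective hypersurfaces in $V$.

\begin{Proposition}\label{prop: quotient}
The following hold:
\begin{enumerate}
\item $V$ is smooth and $q\colon U\to V$ is finite and flat of degree $2$.
\item $L:=\OO_W(1)|_V$ is a line bundle, $\OO_W(m)|_V\cong L^m$ for all $m\in\ZZ$, and $q^*L\cong\OO_U(1)$.
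\item For all $m\in\ZZ$, there is an exact sequence of vector bundles on $V$
\begin{equation}\label{eq: fundamental}
0\to L^m\to q_*\OO_U(m)\overset{\delta}{\to}L^{m+1}\to 0 .
\end{equation}
\end{enumerate}
\end{Proposition}

\begin{proof}
Choose indices $i\neq j$ and $l$, and set $t=x_l^2\,\delta(x_ix_j)\in A_5$. Let $B=S[t^{-1}]$ and $C=A[t^{-1}]$. These are $\ZZ$-graded rings and $C$ is the kernel of $\delta$ on $B$. As the indices vary, the affine schemes $\Spec B_0$ cover $U$ and their images $\Spec C_0$ cover $V$. We set
\begin{equation}\label{eq: chart}
e=\frac{\delta(x_ix_j)}{x_l^2}\in C_1,\qquad u=\frac{x_ix_j}{x_l^2}\in B_0,\qquad D=e^{-1}\delta .
\end{equation}
The element $e$ is a unit in $C$, so $C_m=C_0e^m$ and $B_m=B_0e^m$. This proves Claim (2).

Since $\delta(e)=0$ and $\delta(u)=e$, the derivation $D$ of $B_0$ satisfies $D^2=0$ and $D(u)=1$, and its kernel is $C_0$. Thus, Claim (1) follows from Lemma \ref{lem: slice}. Finally, $\delta(be^m)=D(b)e^{m+1}$ for $b\in B_0$. By the same lemma, $\delta\colon B_m\to B_{m+1}$ has kernel $C_m$ and image $C_{m+1}$, which is Claim (3).
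\end{proof}

Next, we establish a substitute for the Euler sequence on $V$.

\begin{Proposition}\label{prop: euler}
There is an exact sequence of vector bundles
\begin{equation}\label{eq: euler}
0\to L^2\overset{\sigma}{\to}\Omega_V\overset{\rho}{\to}(L^{-1})^{\oplus(n+2)}\overset{\tau}{\to}q_*\OO_U\to 0 .
\end{equation}
In particular, $\omega_V\cong L^{-n-1}$.
\end{Proposition}

\begin{proof}
First, we define the maps. If $b$ is a local section of $q_*\OO_U$, then $b^2$ is a section of $\OO_V$. The map $b\mapsto d(b^2)\in\Omega_V$ is additive, it vanishes on $\OO_V$, and $d((cb)^2)=c^2d(b^2)$ for $c\in\OO_V$. By \eqref{eq: fundamental}, we have $q_*\OO_U/\OO_V\cong L$, so we obtain a Frobenius-linear map $L\to\Omega_V$, that is, a linear map $\sigma\colon L^2\to\Omega_V$. On the chart \eqref{eq: chart}, it is given by $\sigma(e^2)=da$ with $a=u^2$. By \eqref{eq: relations}, each $\partial_m$ preserves $A$ and hence defines a derivation $\OO_V\to L^{-1}$. We set
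$$
\rho(dc)=(\partial_0c,\dots,\partial_{n+1}c),\qquad \tau(c_0,\dots,c_{n+1})=\sum_m c_mx_m .
$$
We have $\rho\circ\sigma=0$ because $\partial_m(u^2)=0$, and $\tau\circ\rho=0$ by Euler's identity.

By Lemma \ref{lem: slice} (2), $\sigma$ is the inclusion of a subbundle and $q^*(\Omega_V/L^2)$ is a subbundle of $\Omega_U$. The pullback of $\rho$ is the composition of $q^*\Omega_V\to\Omega_U$ with the inclusion $\Omega_U\subseteq\OO_U(-1)^{\oplus(n+2)}$ of the Euler sequence. Since $q$ is faithfully flat, $\rho$ identifies $\Omega_V/L^2$ with a subbundle of rank $n$.

To see that $\tau$ is surjective, we use the identities
\begin{align*}
\delta(x_ix_j)&=\delta(x_j)\cdot x_i+\delta(x_i)\cdot x_j,\\
x_ix_j\,\delta(x_ix_j)&=x_j^2\delta(x_i)\cdot x_i+x_i^2\delta(x_j)\cdot x_j,
\end{align*}
in which the coefficients of $x_i$ and $x_j$ lie in $A$. Dividing the first by $\delta(x_ix_j)$ and the second by $t$ shows that the basis $1,u$ of $B_0$ over $C_0$ lies in the image of $\tau$. Thus, $\ker\tau$ is a subbundle of rank $n$ containing the image of $\rho$, and so the two coincide.

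Finally, $\det q_*\OO_U\cong L$ by \eqref{eq: fundamental}, hence $\omega_V\cong L^2\otimes L^{-n-2}\otimes L^{-1}$.
\end{proof}

Every $f\in A_4$ defines a section of $L^4$. We call $f$ \emph{admissible} if it has no zero on $\Sigma$ and its zero scheme in $V$ is smooth of dimension $n$.

\begin{Proposition}\label{prop: bertini}
For every closed point $v\in V$, the map $A_4\to L^4\otimes\OO_V/\mathfrak m_v^2$ is surjective. In particular, a general element of $A_4$ is admissible.
\end{Proposition}

\begin{proof}
Let $x\in U$ be the point over $v$. The fiber of $q$ over $v$ is local of length $2$, so $\mathfrak m_x^2\subseteq\mathfrak m_v\OO_U$, and therefore $\mathfrak m_x^4\subseteq\mathfrak m_v^2\OO_U$. The map $S_3\to\OO_U(3)\otimes\OO_U/\mathfrak m_x^4$ is surjective, because the polynomials of degree at most $3$ in affine coordinates centered at $x$ span $\OO_U/\mathfrak m_x^4$. Hence, the first map in
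$$
S_3\longrightarrow q_*\OO_U(3)\otimes\OO_V/\mathfrak m_v^2\overset{\delta}{\longrightarrow}L^4\otimes\OO_V/\mathfrak m_v^2
$$
is surjective. The second one is surjective by \eqref{eq: fundamental}. The composition factors through $\delta(S_3)\subseteq A_4$, which proves the first statement.

It follows that the pairs $(v,f)\in V\times A_4$ such that $f$ vanishes to order at least $2$ at $v$ form a subbundle of corank $n+2$ of the trivial bundle $V\times A_4$. As $\dim V=n+1$, this subbundle does not dominate $A_4$. Moreover, $\Sigma$ is finite and $A_4$ contains all $x_m^4$, so a general $f$ has no zero on $\Sigma$.
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{sec: main}

For the rest of the article, we fix an admissible $f\in A_4$, and we let $X\subseteq W$ and $P\subseteq\PP$ be its zero schemes. Thus, $X$ is a smooth projective subscheme of $V$ and $P=q^{-1}(X)\subseteq U$ is a quartic hypersurface. We keep writing $L$ for $L|_X$. Since \eqref{eq: fundamental} consists of vector bundles, it restricts to an exact sequence
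\begin{equation}\label{eq: restricted}
0\to L^m\to q_*\OO_P(m)\overset{\delta}{\to}L^{m+1}\to 0
\end{equation}
on $X$. Let $R=S/(f)$. As for every quartic hypersurface of dimension $n$, we have
\begin{equation}\label{eq: quartic}
\begin{gathered}
H^0(P,\OO_P(m))=R_m,\qquad H^i(P,\OO_P(m))=0\ \text{ for } 0<i<n,\\
H^n(P,\OO_P(m))=0\ \text{ for } m>2-n .
\end{gathered}
\end{equation}
Since $\delta(f)=0$, the derivation $\delta$ descends to $R$ and turns it into a complex
$$
0\to R_0\overset{\delta}{\to}R_1\overset{\delta}{\to}R_2\to\cdots .
$$
We denote its cohomology in degree $m$ by $H^m(R,\delta)$. By Proposition \ref{prop: bertini}, the following statement implies Theorem \ref{Main}.

\begin{Theorem}[\emph{cf.} Theorem \ref{Main}]\label{Mainwithdetails}
Let $X$ be defined by an admissible $f\in A_4$. Then:
\begin{enumerate}
\item $X$ is a Fano variety of dimension $n$. The line bundle $L$ is ample, $\omega_X\cong L^{3-n}$, and $c_1(L)^n=2$.
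\item For all $m\in\ZZ$, we have $H^0(X,L^m)=\ker(\delta\colon R_m\to R_{m+1})$ and
$$
H^i(X,L^m)\cong H^{i+m}(R,\delta)\qquad\text{for } 0<i<n .
$$
\item $H^i(X,L^{-i})\cong k$ for $0<i<n$, and $H^3(X,\OO_X)\cong k$.
\item $\chi(\OO_X)=0$.
\item The composition $\sigma_X\colon L^2\to\Omega_V|_X\to\Omega_X$ has only finitely many zeros, and $P$ is integral.
\end{enumerate}
\end{Theorem}

\begin{proof}
For Claim (1), note that $X$ is connected, being homeomorphic to $P$. The morphism $q\colon P\to X$ is finite and flat of degree $2$ and $q^*L\cong\OO_P(1)$. Thus, $L$ is ample and $2c_1(L)^n=\deg P=4$. By adjunction and Proposition \ref{prop: euler}, we have $\omega_X\cong L^{-n-1}\otimes L^4=L^{3-n}$, and this is anti-ample since $n\geq4$.

For Claim (2), we take the long exact cohomology sequence of \eqref{eq: restricted} and use \eqref{eq: quartic}. It starts with
$$
0\to H^0(X,L^m)\to R_m\overset{\delta}{\to}H^0(X,L^{m+1})\to H^1(X,L^m)\to 0 .
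$$
As $H^0(X,L^{m+1})$ embeds into $R_{m+1}$, this gives the description of $H^0(X,L^m)$ for all $m$, and then it gives $H^1(X,L^m)\cong H^{m+1}(R,\delta)$. For $2\leq i<n$, the connecting map $H^{i-1}(X,L^{m+1})\to H^i(X,L^m)$ is an isomorphism, so the claim follows by induction on $i$.

For Claim (3), observe that $H^0(R,\delta)=k$. Hence, $H^i(X,L^{-i})\cong k$ for $0<i<n$ by Claim (2). By Serre duality, $H^3(X,\OO_X)$ is dual to $H^{n-3}(X,L^{3-n})$, which is the case $i=n-3$.

Next, let us show Claim (4). If $3-n\leq m\leq-1$, then $\chi(\OO_P(m))=0$ by \eqref{eq: quartic}, so $\chi(L^m)=-\chi(L^{m+1})$ by \eqref{eq: restricted}. Therefore, $\chi(L^{3-n})=(-1)^{n-3}\chi(\OO_X)$. On the other hand, $\chi(L^{3-n})=\chi(\omega_X)=(-1)^n\chi(\OO_X)$ by Serre duality. The two signs are opposite, so $\chi(\OO_X)=0$.

Finally, for Claim (5), let $Z\subseteq X$ be the reduced zero locus of $\sigma_X$. Both $\sigma(L^2)|_X$ and the conormal bundle $L^{-4}$ of $X$ are line subbundles of $\Omega_V|_X$, and they coincide along $Z$. Thus, the ample line bundle $L^6$ is trivial on the projective scheme $Z$, so $Z$ is finite. On the chart \eqref{eq: chart}, the cover $P\to X$ is given by $T^2=a$ and $\sigma_X(e^2)=da$, so $P$ is smooth over $X\setminus Z$ as a $k$-scheme. A hypersurface of dimension $n\geq 2$ with isolated singularities is normal and connected, hence integral.
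\end{proof}

We end the section by deducing the first two corollaries.

\begin{proof}[Proof of Corollary \ref{cor: pathologies}]
Let $\Lambda$ be a Noetherian local domain of characteristic $0$ with residue field $k$, and assume that $X$ is the closed fiber of a flat proper $\Lambda$-scheme $\mathcal X$. Then, $\mathcal X$ is smooth over $\Lambda$ and $\omega_{\mathcal X/\Lambda}^{-1}$ is ample, since both properties hold on the closed fiber. By Kodaira vanishing in characteristic $0$, the structure sheaf of the generic fiber has positive Euler characteristic. This contradicts $\chi(\OO_X)=0$. Formal liftings over a complete $\Lambda$ are excluded as well: the ample line bundle $\omega_X^{-1}$ extends to them, so they are algebraizable.

By \cite[Corollaire 2.8]{DI}, a smooth projective variety $Y$ that lifts to $W_2(k)$ satisfies $H^i(Y,M^{-1})=0$ for all ample $M$ and all $i<\min(\dim Y,p)$. Since $H^1(X,L^{-1})\neq0$, the variety $X$ does not lift to $W_2(k)$.

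Let $g\colon\PP^1\to X$ be non-constant. Since $\sigma_X$ has only finitely many zeros, $g^*\sigma_X$ embeds the line bundle $g^*L^2$ of positive degree into $g^*\Omega_X$. Hence, $g^*T_X$ is not globally generated, that is, $g$ is not free. A smooth proper variety is separably uniruled if and only if it contains a free rational curve \cite[Theorem IV.1.9]{Kollar}, so $X$ is not separably uniruled. In particular, it is not separably unirational and thus not stably rational.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: threshold}]
If $n\geq4$, then (2), (3), and (4) fail by Theorem \ref{Main} and Corollary \ref{cor: pathologies}. If $n\leq2$, then a Fano variety is $\PP^1$, $\PP^1\times\PP^1$, or a blow-up of $\PP^2$ in distinct points. So, it lifts to $W(k)$, and it satisfies Kodaira vanishing by the result of \cite{DI} quoted above. If $n=3$, both properties are proved in \cite{KT}. In all these cases, (3) follows from (2).
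\end{proof}

\section{Computing cohomology and Picard schemes}\label{sec: computing}

We keep the notation of Section \ref{sec: main} and calculate the invariants in Corollary \ref{cor: table}. Except for the Chern numbers, we do this for all $n\geq 4$.

\subsection{Cohomology}
By Theorem \ref{Mainwithdetails} (2), we only need to know the cohomology of the complex $(R,\delta)$.

\begin{Proposition}\label{prop: cohomology}
Set $I_1=\{0,3\}$ and $I_0=\{0,1,2,3\}$. Then, for $0<i<n$ and $m\in\ZZ$, we have $h^i(X,L^m)=1$ if $i+m\in I_\eps$, and $h^i(X,L^m)=0$ otherwise. Moreover, $h^0(X,L)=1-\eps$.
\end{Proposition}

\begin{proof}
The derivation $x^2\partial/\partial x$ of $k[x]$ kills the even powers of $x$ and maps the odd powers bijectively to the positive even powers. Thus, its cohomology is $k$, placed in degree $0$. The complex $(S,\delta)$ is the tensor product of the complexes $(k[x_m],\delta)$, and the short exact sequence $0\to S(-4)\to S\to R\to0$ yields exact sequences
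$$
H^{m-4}(S,\delta)\overset{f}{\to}H^m(S,\delta)\to H^m(R,\delta)\to H^{m-3}(S,\delta)\overset{f}{\to}H^{m+1}(S,\delta).
$$

Assume $\eps=1$. By the K\"unneth formula, the cohomology of $(S,\delta)$ is $k$, placed in degree $0$. Hence, $H^m(R,\delta)$ is one-dimensional for $m\in\{0,3\}$ and zero otherwise.

Assume $\eps=0$. By the K\"unneth formula, setting $x_1=\dots=x_{n+1}=0$ identifies the cohomology ring of $(S,\delta)$ with $k[x_0]$. The class of $f$ is $f(1,0,\dots,0)x_0^4$, and the coefficient is non-zero because $[1:0:\dots:0]\in\Sigma$. Hence, the cohomology of $(R,\delta)$ is $k[x_0]/(x_0^4)$.

Finally, $H^0(X,L)$ is the kernel of $\delta\colon S_1\to S_2$. It is zero if $\eps=1$, and it is spanned by $x_0$ if $\eps=0$.
\end{proof}

\subsection{The Picard scheme}
Let $G$ be the additive group scheme of linear forms $\ell=\sum a_mx_m$ with $\delta(\ell)=\ell^2$, where $\delta$ is extended linearly in the coefficients. It is defined by $a_0^2=\eps a_0$ and $a_m^2=a_m$ for $m\geq1$. So, $G\cong(\ZZ/2\ZZ)^{n+2}$ if $\eps=1$, and $G\cong(\ZZ/2\ZZ)^{n+1}\times\alpha_2$ if $\eps=0$.

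\begin{Proposition}\label{prop: picard}
We have $\Pic_X\cong\ZZ\times G$, where the first factor is generated by $L$. In particular, $X$ has Picard number $1$ and $\Pic_X^\tau\cong G$.
\end{Proposition}

\begin{proof}
By the Grothendieck--Lefschetz theorem \cite[Expos\'e XII, Corollaire 3.7]{SGA2}, the Picard group of a possibly singular hypersurface of dimension at least $3$ is generated by $\OO(1)$. Since $H^1(P,\OO_P)=0$, it follows that $\Pic_P$ is the constant group scheme $\ZZ$. As $q^*L\cong\OO_P(1)$, we get $\Pic_X\cong\ZZ\times K$ with $K=\ker(q^*)$. It remains to identify $K$ with $G$.

Let $\Lambda$ be a $k$-algebra. We base change $X$, $P$, and \eqref{eq: restricted} to $\Lambda$ without changing the notation. Zariski locally on $\Spec\Lambda$, a point of $K(\Lambda)$ is a line bundle $M$ on $X$ that admits an isomorphism $q^*M\cong\OO_P$. Under such an isomorphism, the maps $\mathrm{id}_M\otimes\delta$ become maps
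$$
\nabla\colon q_*\OO_P(m)\to q_*\OO_P(m+1)
$$
with $\nabla(bs)=\delta(b)s+b\nabla(s)$ and $\nabla^2=0$. Hence, $\nabla=\delta+\ell$ for the linear form $\ell=\nabla(1)$, and $0=\nabla^2(1)=\delta(\ell)+\ell^2$ in $R_2\otimes\Lambda=S_2\otimes\Lambda$. The isomorphism $q^*M\cong\OO_P$ is unique up to a unit of $\Lambda$, so $\ell$ depends only on $M$, and it is additive in $M$. We obtain a homomorphism $K\to G$. It is a monomorphism, because $M$ is the kernel of $\delta+\ell$ on $q_*\OO_P$ by \eqref{eq: restricted}.

Conversely, let $\ell\in G(\Lambda)$. Then, $\nabla=\delta+\ell$ satisfies $\nabla^2=0$. Let $M$ be its kernel on $q_*\OO_P$. On the chart \eqref{eq: chart}, the sections
$$
e^{-1}\nabla(1)=\ell/e\qquad\text{and}\qquad e^{-1}\nabla(u)=1+u\ell/e
$$
lie in $M$, and at every point at least one of them is a unit. If $s$ is a local section of $M$ that is a unit, then $\nabla(bs)=\delta(b)s$, so $M=\OO_X\cdot s$ locally. Thus, $M$ is a line bundle and the natural map $q^*M\to\OO_P$ is an isomorphism. The operator associated to $M$ is $\nabla$, since both operators satisfy the Leibniz rule and kill $s$. So, $K\to G$ is an isomorphism.
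\end{proof}

\subsection{Chern numbers}
Let $n=4$ and $h=c_1(L)$. By \eqref{eq: fundamental}, \eqref{eq: euler}, and the conormal sequence of $X\subseteq V$, we have
$$
c(T_X)=\frac{(1+h)^6(1-2h)}{(1-h)(1+4h)}=1+h+4h^2-18h^3+45h^4 .
$$
Since $h^4=2$, this gives
$$
c_1^4=2,\qquad c_1^2c_2=8,\qquad c_2^2=32,\qquad c_1c_3=-36,\qquad c_4=90 .
$$

\begin{Remark}
These numbers give a second proof of Theorem \ref{Mainwithdetails} (4) for $n=4$. Indeed, by Hirzebruch--Riemann--Roch,
$$
720\,\chi(\OO_X)=-c_1^4+4c_1^2c_2+3c_2^2+c_1c_3-c_4=-2+32+96-36-90=0 .
$$
\end{Remark}

Together with Propositions \ref{prop: cohomology} and \ref{prop: picard}, this accounts for all entries of Table \ref{table} and completes the proof of Corollary \ref{cor: table}.

\end{document}
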